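\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\title{Superexponential decay of passive scalars\\ in smooth time-periodic planar flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider the advection-diffusion equation on the two-dimensional torus, with fixed diffusivity and a smooth, incompressible, time-periodic velocity field. We prove that, for every $p>0$, the fields for which some nonzero solution decays at least as fast as $e^{-t^p}$ are dense in the $C^\infty$ topology. Thus smooth periodic stirring admits no exponential lower bound on scalar decay, and its Floquet solutions need not be complete. The solution is built from short-lived wave packets, whose errors are cancelled by a small change of the flow. Since this change is repeated in every period, it also acts on all the other packets. A random choice of wave vectors makes these unwanted interactions harmless, and a fixed point argument gives an exact solution.

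\medskip
\noindent\textit{AMS subject classification:} 35B10, 35B40, 35K15, 35P10, 76F25.

\noindent\textit{Keywords:} passive scalar; time-periodic flows; Floquet theory; superexponential decay; wave packets.
\end{abstract}

\section{Introduction}

A basic question about the mixing of heat or dye is how fast stirring and diffusion together can remove fluctuations. The standard model is
\begin{equation}\label{AD}
\partial_tu+v\cdot\nabla u=\kappa\Delta u,\qquad t\ge0,\quad x\in\T^2=\R^2/2\pi\Z^2,
\end{equation}
where $\kappa>0$ is fixed and $v$ is divergence-free. For uniformly Lipschitz flows, logarithmic convexity shows that a nonzero solution decays at most double exponentially \cite{Poon,MD}. Computations suggest much more: the length scale of the scalar settles at the Batchelor scale, and the decay is only exponential \cite{MD}. Exponential lower bounds have been proved for some random flows \cite{HPRY}.For time-periodic flows, the usual explanation is that the solution approaches a Floquet solution, or ``strange eigenmode'' \cite{Pier}. Liu and Haller \cite{LH} justified this under a spectral gap condition. Behind it lies a long-standing problem on periodic parabolic equations, studied in Kuchment's book \cite[Chapter 5]{Kuch}: are the Floquet solutions complete, and can a solution decay faster than every exponential? Floquet theory is valid in one space dimension \cite{CLM}. For steady flows, completeness follows from the theorem of Keldysh \cite{GK}. For \eqref{AD} the gap method fails, because at high frequencies the gaps of the Laplacian are much smaller than the advection term.

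The counterexamples known to us concern other equations or give up periodicity. Miller's example \cite{Mil} has a variable diffusion matrix that is only H\"older continuous. Eden, Zelik and Kalantarov \cite{EZK} use an abstract nonlocal perturbation, and Kostianko and Zelik \cite{KZ} use a system. Without periodicity in time, Meshkov \cite{Mes} obtained superexponential decay with a bounded complex potential. Rowan \cite{Row} obtained it for incompressible flows that are bounded on $\T^2$, Lipschitz on $\T^3$, or smooth on $\T^4$. In these last constructions, each transfer of the solution to a higher frequency is made by a new perturbation, which is then switched off. In a periodic flow nothing can be switched off.

In this paper, we settle the problem for \eqref{AD}. Fix $\kappa$, a period $T$ and an exponent $p$. We show that every smooth $T$-periodic incompressible flow has an arbitrarily small $C^\infty$ perturbation, in the same class, with a nonzero solution satisfying
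\[
\|u(t)\|_{L^2}\le Ce^{-t^p}.
\]
This is Theorem \ref{main}. It follows that the Floquet solutions are incomplete for a dense set of flows (Corollary \ref{floquet}). To our knowledge, no time-periodic flow with a superexponentially decaying scalar was known, in any dimension.

We prescribe the decay and divide the solution by it. Near a wave that is stretched by a shear, the normalized equation has localized approximate solutions and a localized right inverse. We cover space-time with these wave packets. An error that the right inverse cannot remove is cancelled by a small oscillating velocity field acting on one packet. Summing approximate solutions and absorbing the error into a coefficient is an idea from the non-uniqueness constructions of H\"ormander \cite{Hor} and Alinhac and Baouendi \cite{AB}. The packets are quasimodes of the kind used in the study of pseudospectra \cite{DSZ}. The new step is to make a single periodic field serve all periods at once.

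Section \ref{sec:blocks} constructs the packets and the correcting fields and selects their wave vectors. Section \ref{sec:analysis} estimates the error and proves the main theorem. Section \ref{sec:floquet} gives the consequence for Floquet theory, and Section \ref{sec:concl} lists what remains open. The Appendix treats a model operator.

\section{Wave packets and correcting fields}\label{sec:blocks}

\subsection{Normalization and scales}

After rescaling time we may assume $\kappa=1$. Let $\cV$ be the space of real, smooth, divergence-free fields on $(\R/T\Z)\times\T^2$. If a unit vector $\be$ is parallel to an integer vector, the lines $x+\R\be$ are closed in $\T^2$. Let $\langle\cdot\rangle_\be$ denote the average along these lines, and define the mean shear
\[
s_\be[v]=\be^\perp\cdot\nabla\langle v\cdot\be\rangle_\be .
\]
It is constant along the same lines. Fix a set $\cE=\{\be_1,\dots,\be_4\}$ of four such vectors, no two of them parallel.

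\begin{lem}\label{generic}
The fields $v\in\cV$ with $\max_{\be\in\cE}|s_\be[v](t,x)|>0$ for all $(t,x)$ are dense in $\cV$.
\end{lem}
\begin{proof}
Choose nonzero $l_j\in\Z^2$ orthogonal to $\be_j$, and add to $v$ the field $\sum_j\be_j(a_j\cos l_j\cdot x+b_j\sin l_j\cdot x)$. This changes $s_{\be_j}[v]$ by $\pm|l_j|(b_j\cos l_j\cdot x-a_j\sin l_j\cdot x)$. The map from $(t,x,a,b)$ to the four mean shears is therefore a submersion, and its zero set is a manifold of dimension $3+8-4=7$. The projection of this manifold to the parameter space $\R^8$ has measure zero.
\end{proof}

Fix such a field $v_0$, and $s_0>0$ with $\max_\be|s_\be[v_0]|\ge4s_0$ everywhere. Fix an integer $A\ge200$ and put
\begin{equation}\label{Lv}
\Lambda(t)=t^{2A},\qquad L_v=\partial_t+v\cdot\nabla-\Delta-\Lambda(t).
\end{equation}
If $L_v\theta=0$, then $u=\exp(-t^{2A+1}/(2A+1))\,\theta$ solves \eqref{AD}. We look for a complex $\theta\ne0$ of polynomial growth.

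The part of the construction near time $n\in\mathbb N$ is called \emph{generation} $n$. Its parameters are
\[
k=k_n=n^A,\qquad h=h_n=n^{1/12}.
\]
All statements below are for large $n$. Let $\vartheta$ be smooth, equal to $1$ on $[0,1]$ and supported in $(-1,2)$. Write
\[
\vartheta(t-n)=\sum_{z\in Z_n}\chi_z(t,x).
\]
Here $Z_n$ is a product grid of $O(kh^4)$ points $z=(t_z,x_z)$ in $[n-1,n+2]\times\T^2$, with spacings comparable to $h^4/k$ in time and $h^{-4}$ in space. The function $\chi_z$ has the usual derivative bounds for these spacings and is supported in the \emph{cell}
\[
D_z=\{|t-t_z|\le h^4/k,\ |x-x_z|\le h^{-4}\}.
\]
Grid points of different generations are regarded as distinct. For each $z$, choose $\be_z\in\cE$ with $|s_{\be_z}[v_0](z)|\ge4s_0$. For $\be\in\cE$ and $0<r\le1$, define the \emph{tube}
\[
B_r(z,\be)=\{|t-t_z|\le rh^5/k,\ \operatorname{dist}(x,x_z+\R\be)\le rh^{-3}\}.
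\]

A \emph{wave} is an expression $e^{i\nu\cdot x}c(t,x)$, with a specified \emph{label} $\nu\in\Z^2$ and a smooth \emph{amplitude} $c$. We measure amplitudes by
\[
|c|_M=\max_{j+|l|\le M}k^{-10j}h^{-8|l|}\|\partial_t^j\partial_x^lc\|_\infty,
\qquad
\|c\|_M=\max_{|l|\le M}n^{-|l|}\|\partial_x^lc\|_\infty .
\]
The norm $\|\cdot\|_M$ of generation $n$ is bounded by the norm $|\cdot|_M$ of any generation $m\le n^{3/2}$.

\medskip
\noindent\textbf{Constants.} Several objects below are Neumann series truncated after $N_n$ terms, where $N_n$ is nondecreasing and tends to infinity. We write $X\lesssim Y$ if $X\le F(N_{n^2})Y$, where $F$ is a nondecreasing function that depends only on $v_0,T,A$ and the number of derivatives being estimated. Only countably many functions $F$ occur, and none depends on the sequence $(N_n)$. We let this sequence grow so slowly that $F(N_{n^2})=O(\log n)$ for each of them. A quantity is \emph{negligible} if it is $O(k^{-r})$ for every $r$, uniformly in all other choices. For instance, any quantity $\lesssim k^Ch^{-N_n}$ is negligible.

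\subsection{Local right inverses}

A field $Q\in\cV$ is \emph{admissible} in generation $n$ if its space-time Fourier coefficients satisfy
\[
\widehat Q(\omega)=0\ \text{ for }|\omega|>h,\qquad \sum_\omega(1+|\omega|)^2|\widehat Q(\omega)|\le\varepsilon_0 .
\]
Here $\varepsilon_0$ is fixed so small that $|s_\be[Q]|\le s_0$ for all $\be\in\cE$. Then $v_0+Q$ is bounded in $C^2$, and each further derivative costs at most a factor $Ch$. In the rest of this section, $Q$ is admissible and $L=L_{v_0+Q}$.

\begin{dfn}
Let $z\in Z_n$ and $\nu\in\Z^2$, and put $q=|\nu|^2-\Lambda(t_z)$. The label $\nu$ is \emph{elliptic} at $z$ if $|q|\ge k^{3/2}$. Writing $\nu=\xi\be+\eta\be^\perp$, we say that $\nu$ is \emph{stretched} at $(z,\be)$ if
\[
|s_\be[v_0](z)|\ge2s_0,\qquad \tfrac12k\le|\xi|\le2k,\qquad \tfrac12kh^{-8}\le|\eta|\le4kh^{-8},\qquad \xi\eta\,s_\be[v_0](z)<0 .
\]
\end{dfn}
The last inequality says that the mean shear increases $|\nu|$. Both notions are independent of $Q$ and invariant under $\nu\mapsto-\nu$.

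\begin{lem}\label{solver}
Let $\nu$ be elliptic at $z$ or stretched at $(z,\be)$. There is a linear operator $R$, depending continuously on $Q$, with the following properties. If $c$ is supported in $B_r(z,\be)$ with $r\le3/4$, then $Rc$ is supported in $B_{r'}(z,\be)$ with $r'=r+CN_nh^{-1/2}$, and
\[
L(e^{i\nu\cdot x}Rc)=e^{i\nu\cdot x}(c+c'),\qquad
|Rc|_M\lesssim k^{-1}h^4|c|_{M+2N_n},\qquad
|c'|_M\lesssim h^{-2N_n}|c|_{M+2N_n}.
\]
The same bounds hold for the norms $\|\cdot\|_M$.
\end{lem}
\begin{proof}
Put $L_\nu=e^{-i\nu\cdot x}Le^{i\nu\cdot x}$. It suffices to find an operator $R_0$ that increases $r$ by at most $Ch^{-1/2}$ and, for $r\le7/8$, satisfies
\begin{equation}\label{first}
|R_0c|_M\le C_Mk^{-1}h^4|c|_M,\qquad |(I-L_\nu R_0)c|_M\le C_Mh^{-2}|c|_{M+2}.
\end{equation}
Indeed, $R=R_0\sum_{j<N_n}(I-L_\nu R_0)^j$ then satisfies $L_\nu R=I-(I-L_\nu R_0)^{N_n}$. All estimates in this proof hold for both families of norms. Write $b=v_0+Q$ and $\delta=h^{9/2}/k$. Let $\varphi$ be a smooth cutoff, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. On the tube,
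\begin{equation}\label{freeze}
|\Lambda(t)-\Lambda(t_z)|\le C(k^2/n)(h^5/k)=Ckh^{-7}.
\end{equation}

\emph{Elliptic labels.} We have $L_\nu=\partial_t+q+E$, where
\[
E=\Lambda(t_z)-\Lambda(t)+i\nu\cdot b-2i\nu\cdot\nabla+b\cdot\nabla-\Delta,
\qquad |Ec|_M\le C_Mn^2(k+|\nu|)|c|_{M+2}.
\]
With $\pm$ the sign of $q$, put
\[
R_0c(t,x)=\pm\int_0^\infty e^{-|q|y}\varphi(y/\delta)\,c(t\mp y,x)\,dy .
\]
This operator has norm at most $1/|q|$. Integration by parts shows that $(\partial_t+q)R_0-I$ has norm at most $Ce^{-|q|\delta/2}$. Considering separately $|\nu|\le2k$ and $|\nu|>2k$, we get $|q|\ge k^{1/2}(k+|\nu|)/3$. This proves \eqref{first}.

\emph{Stretched labels.} Let $\ell$ be the length of the closed lines in direction $\be$, and put
\[
\bar b=\langle b\cdot\be\rangle_\be,\qquad
g(t,x)=\frac1{2\ell}\int_0^\ell y\,(b\cdot\be-\bar b)(t,x+y\be)\,dy .
\]
Then $2\be\cdot\nabla g=b\cdot\be-\bar b$, and $g$ obeys the same derivative bounds as $b$. Direct computation gives
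\[
e^{-g}L_\nu e^{g}=\partial_t+|\nu|^2-\Lambda(t)-2i\nu\cdot\nabla+i\xi\bar b+i\eta\,\be^\perp\cdot(b-2\nabla g)+D,
\]
where
\[
D=-\Delta+(b-2\nabla g)\cdot\nabla+\partial_tg+b\cdot\nabla g-\Delta g-|\nabla g|^2 .
\]
Let $\rho$ be the signed distance to $x_z+\R\be$, with $\nabla\rho=\be^\perp$. Put $b_z=\bar b(z)$ and $s=s_\be[b](z)$, so that $|s|\ge s_0$ and $\xi\eta s<0$. The function $\bar b$ depends only on $(t,\rho)$. On the tube, Taylor's formula gives $\bar b=b_z+s\rho+O(h^{-6})$. Hence
\begin{equation}\label{model}
e^{-g}L_\nu e^{g}=\cM+E,\qquad \cM=\partial_t+q+i\xi(b_z+s\rho)-2i\nu\cdot\nabla,\qquad |Ec|_M\le C_Mkh^{-6}|c|_{M+2}.
\end{equation}
Here we used \eqref{freeze}, $|\eta|\le4kh^{-8}$ and $|Dc|_M\le C_Mn^2|c|_{M+2}$. A derivative of order $j\ge1$ of the Taylor remainder is $O(h^j)$ and has weight at most $h^{-8j}$, so it is also covered by \eqref{model}.

By Lemma \ref{modelinv}, there is an operator $S$ with the required support property such that $S$ has norm $O(h^4/k)$ and $\cM S-I$ has norm $O(e^{-h/C})$. Thus $R_0=e^gSe^{-g}$ satisfies \eqref{first}.
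\end{proof}

We apply $R$ to a wave by applying it to the amplitude and keeping the label. If a label is both elliptic and stretched, we use the elliptic construction.

\subsection{Packets and their use as controls}

For $z\in Z_n$, let $\mathcal A_z$ be the set of $\alpha=\xi\be_z+\eta\be_z^\perp\in\Z^2$ such that
\[
\big||\alpha|-t_z^A\big|\le1,\qquad \xi>0,\qquad kh^{-8}\le|\eta|\le2kh^{-8},\qquad \eta\,s_{\be_z}[v_0](z)<0 .
\]
These are the lattice points near a circular arc of length comparable to $kh^{-8}$, so $|\mathcal A_z|\ge k/n$. Every label within distance $k/n$ of $\pm\mathcal A_z$ is stretched at $(z,\be_z)$.

\begin{lem}\label{packet}
For $\alpha\in\mathcal A_z$ there is a wave $\Theta=e^{i\alpha\cdot x}G$, supported in $B_{1/2}(z,\be_z)$ and depending continuously on $Q$, such that
\[
|G|_M\lesssim1,\qquad |G|\ge1/C\ \text{ on }D_z,\qquad \|L\Theta\|_\infty\ \text{ is negligible}.
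\]
\end{lem}
\begin{proof}
Use \eqref{model} with $\nu=\alpha$, and note that $|q|\le Ck$. Put $t'=t-t_z$ and $\mu=-\xi s/(4\eta)$. Then $\mu$ is positive and comparable to $h^8$. The function
\[
\Gamma=\exp\Big(-i\xi b_zt'-\frac{iq\rho}{2\eta}-\mu\rho^2+\frac\mu2(\rho+2i\eta t')^2\Big)
\]
satisfies $\cM\Gamma=0$ and $|\Gamma|=\exp(-\mu\rho^2/2-2\mu\eta^2t'^2)$. Its modulus is at least $1/C$ on $D_z$ and at most $e^{-h^2/C}$ outside $B_{1/8}$. On the tube, a space derivative of $\Gamma$ costs at most $Ch^8$, and a time derivative at most $Ck$.

Let $G_0$ be $e^g\Gamma$ times a standard cutoff that equals $1$ on $B_{1/8}$ and is supported in $B_{1/4}$. Then $|G_0|_M\le C_M$, and $|L_\alpha G_0|_M\le C_Mkh^{-6}$ by \eqref{model}. Take $G=G_0-RL_\alpha G_0$. By Lemma \ref{solver}, $|G-G_0|_M\lesssim h^{-2}$ and $L\Theta$ is negligible.
\end{proof}

We call $\Theta$ a \emph{packet}, and $\alpha$ its \emph{carrier}. An incompressible field acting on a packet can produce a prescribed wave.

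\begin{lem}\label{control}
Let $\Theta$ be as above. Suppose that $\zeta\in\Z^2$ is not elliptic at $z$, and that $|\zeta\pm\alpha|\ge k/n$ for both signs. For each $c$ supported in $D_z$, there is a complex divergence-free field $W=e^{i(\zeta-\alpha)\cdot x}w$, supported in $D_z$, such that
\[
W\cdot\nabla\Theta=e^{i\zeta\cdot x}(c+c'),\qquad |w|_M\lesssim|c|_{M+N_n+1},\qquad |c'|_M\lesssim h^{-2N_n}|c|_{M+N_n}.
\]
It depends linearly on $c$ and continuously on $Q$.
\end{lem}
\begin{proof}
Take $W=\nabla^\perp(e^{i(\zeta-\alpha)\cdot x}\psi)$. Then $W\cdot\nabla\Theta=e^{i\zeta\cdot x}(dG\psi+E\psi)$, where
\[
d=-\zeta^\perp\cdot\alpha,\qquad E\psi=i\psi\,(\zeta-\alpha)^\perp\cdot\nabla G+\nabla^\perp\psi\cdot(i\alpha G+\nabla G).
\]
Since $|\zeta|=|\alpha|+O(k^{1/2})$, the hypothesis gives $|d|\ge k^2/(Cn)$. Also $|E\psi|_M\lesssim kh^8|\psi|_{M+1}$, and $|G|$ is bounded below on $D_z$. Because $nh^8/k\le h^{-2}$, the function
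\[
\psi=(dG)^{-1}\sum_{j<N_n}\big(-E(dG)^{-1}\big)^jc
\]
has the required properties.
\end{proof}

\subsection{Random choice of the carriers}

The real field $W+\overline W$ will be repeated with period $T$. When it meets a packet with carrier $\beta$, it creates the labels $\beta\pm(\zeta-\alpha)$. We want the unwanted labels to be elliptic. To have room for choice, we give each grid point $J=5A$ carriers $\alpha_{z,1},\dots,\alpha_{z,J}\in\mathcal A_z$.

Let $z\in Z_m$. A pair $(z',j')$, with $z'\in Z_n$ and $1\le j'\le J$, is a \emph{neighbor} of $z$ if
\begin{equation}\label{neighbor}
k_n\le n^2k_m\qquad\text{and}\qquad B_1(z',\be_{z'})\ \text{ meets }\ D_z+(T\Z\times\{0\}).
\end{equation}
The first condition implies $n\le m^2$. For each such $n$, the second condition allows at most $C(h_n+n^2h_m^4)\le Cm^5$ values of $t_{z'}$, and there are at most $Cm^2$ values of $x_{z'}$. Hence $z$ has at most $m^{10}$ neighbors. They include the pairs $(z,j)$.

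\begin{lem}\label{carriers}
The carriers can be chosen so that the following holds for all large $m$. Let $z\in Z_m$, and let $\zeta\in\Z^2$ be neither elliptic at $z$ nor stretched at any $(z,\be)$, $\be\in\cE$. Then there is an index $j=j(z,\zeta)$ such that $\alpha=\alpha_{z,j}$ satisfies $|\zeta\pm\alpha|\ge k_m/m$ and
\begin{equation}\label{nonres}
\Big||\beta\pm(\zeta-\alpha)|^2-|\beta|^2\Big|\ge k_m^2m^{-31},\qquad \beta=\alpha_{z',j'},
\end{equation}
for every neighbor $(z',j')$ of $z$ and both signs, except for $(z',j')=(z,j)$ with the sign $+$.
\end{lem}
\begin{proof}
Write $k=k_m$. We first show that, for any choice of carriers,
\begin{equation}\label{away}
|\zeta\pm\beta|\ge k/m\quad\text{for the carrier $\beta$ of every neighbor of $z$.}
\end{equation}
Suppose that this fails for $(z',j')$, with $z'\in Z_n$. Comparing lengths gives $|t_{z'}^A-t_z^A|\le2m^{A-1}$, so $n=m+O(1)$. Put $\be=\be_{z'}$. The function $s_\be[v_0]$ is $T$-periodic and constant in the direction $\be$. Thus \eqref{neighbor} gives $s_\be[v_0](z)=s_\be[v_0](z')+o(1)$. Since $k/m=o(kh^{-8})$, the label $\zeta$ is then stretched at $(z,\be)$, a contradiction.

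For $(z',j')=(z,j)$ and the sign $-$, the bound \eqref{nonres} follows from \eqref{away}, because
\[
|2\alpha-\zeta|^2-|\alpha|^2=2|\alpha-\zeta|^2+O(k^{3/2}).
\]

Now choose all carriers independently and uniformly. Fix $z$, $\zeta$, a sign, and a vector $\beta$ satisfying \eqref{away}. With $y=\beta\pm\zeta$,
\[
|\beta\pm(\zeta-\alpha)|^2-|\beta|^2=|y|^2+\Lambda(t_z)-|\beta|^2\mp2\alpha\cdot y+O(k).
\]
If \eqref{nonres} fails, then $\alpha$ lies in a fixed strip of width $Ckm^{-30}$. Such a strip meets the circle of radius $t_z^A$ in at most two arcs, of total length at most $Ckm^{-15}$. It therefore contains at most $Ckm^{-15}$ points of $\mathcal A_z$. So \eqref{nonres} fails for a uniform $\alpha\in\mathcal A_z$ with probability at most $Cm^{-14}$.

Suppose that no index $j$ works. For each $j$, pick a neighbor other than $(z,j)$ for which \eqref{nonres} fails, and call it the witness of $j$. Draw an arrow from $j$ to $j'$ if the witness is $(z,j')$. A loopless graph of out-degree at most one is $3$-colorable. Hence there is a set $I\subset\{1,\dots,J\}$ with $|I|\ge J/3$ whose witnesses all lie outside $\{z\}\times I$.

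Fix $I$, and condition on all carriers outside $\{z\}\times I$. The events that $j\in I$ has a witness among these carriers are independent, and each has probability at most $Cm^{10}m^{-14}\le m^{-3}$. Thus no index works with probability at most $2^Jm^{-J}$. There are $O(m^{4A})$ pairs $(z,\zeta)$ in generation $m$. Since $J=5A$, the Borel--Cantelli lemma completes the proof.
\end{proof}

We fix such carriers from now on. They do not depend on $Q$.

\section{Error analysis and the exact solution}\label{sec:analysis}

Given a small source $f$, we construct a flow $v$ and a function $\theta$ for which $L_v\theta-f$ is much smaller than the bound on $f$. We then choose $f$ to cancel this difference.

\subsection{Construction of the flow}

Fix an integer $M_*\ge1$ and a small $\varepsilon>0$, and put
\[
M_0=M_*+1200A+10,\qquad a_0=10M_0+200 .
\]
The first generation $n_0$ will be chosen last, and no constant depends on it. Let $\Omega_n=[n,n+1]\times\T^2$, and let $\cX$ be the set of sequences $f=(f_n)_{n\ge n_0}$ with
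\[
f_n\in L^2(\Omega_n;\mathbb C),\qquad \|f_n\|_{L^2}\le k_n^{-a_0}.
\]
We extend each $f_n$ by zero. In the product of the weak topologies, $\cX$ is convex, compact and metrizable.

Given $f\in\cX$, we define fields $P_n\in\cV$ recursively. Suppose that $\sum_{n_0\le m<n}\|P_m\|_{C^{M_0}}\le\varepsilon$. Put
\[
P^{\rm low}=\sum_{n_0\le m\le n^{2/3}}P_m,
\]
and let $Q_n$ be the part of $P^{\rm low}$ with space-time frequencies at most $h$. For small $\varepsilon$, the field $Q_n$ is admissible, and
\begin{equation}\label{mid}
\|P^{\rm low}-Q_n\|_\infty\le Ch^{3-M_0}\le k^{-100}.
\end{equation}
In generation $n$ we apply Section \ref{sec:blocks} with $L=L_{v_0+Q_n}$. Let $\Theta_{z,j}$ be the packet with carrier $\alpha_{z,j}$.

Expand $f_n$ in a Fourier series on $[n-1,n+2]\times\T^2$, with frequencies $(\tau,\zeta)$. Let $f_n^\sharp$ be the part with $|\tau|+|\zeta|^2>k^{10}$. Then
\begin{equation}\label{atoms}
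f_n=\vartheta(t-n)f_n^\sharp+\sum_{z\in Z_n}\ \sum_{|\tau|+|\zeta|^2\le k^{10}}e^{i\zeta\cdot x}c_{z,\tau,\zeta},
\qquad c_{z,\tau,\zeta}=\widehat f_n(\tau,\zeta)e^{i\tau t}\chi_z .
\end{equation}
The sum has at most $k^{22}$ terms, and $|c_{z,\tau,\zeta}|_M\le C_M\|f_n\|_{L^2}$.

A term is of \emph{type I} if $\zeta$ is elliptic at $z$ or stretched at some $(z,\be)$. For such a term we fix a suitable $\be$, independently of $f$. All other terms are of \emph{type II}. For a term of type II, let $W=e^{i(\zeta-\alpha)\cdot x}w$ be the field given by Lemma \ref{control} for the packet $\Theta_{z,j(z,\zeta)}$. We say that $W$ is \emph{assigned} to this packet. Define
\[
P_n(t,x)=\sum_{l\in\Z}\ \sum_{\text{type II}}(W+\overline W)(t+lT,x).
\]
Then $P_n\in\cV$, and
\begin{equation}\label{Pn}
\begin{gathered}
\sum_{\text{type II}}|w|_M\lesssim k^{22}\|f_n\|_{L^2},\\
\|P_n\|_{C^M}\le C_Mk^{23+10M}\|f_n\|_{L^2},\qquad
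\|\nabla_x^MP_n\|_\infty\le C_Mk^{23+M}\|f_n\|_{L^2}.
\end{gathered}
\end{equation}
For large $n_0$, these bounds keep $\sum_m\|P_m\|_{C^{M_0}}$ below $\varepsilon$, so the recursion continues. We obtain
\[
P=\sum_{n\ge n_0}P_n,\qquad v=v_0+P,\qquad \|P\|_{C^{M_0}}\le\varepsilon .
\]

\subsection{The error estimate}

\begin{lem}\label{error}
For $f\in\cX$ and $n\ge n_0$, there is a function $\theta_n$, supported in $[n-2,n+3]\times\T^2$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $\big\|\theta_n-\sum_{z\in Z_n}\sum_{j\le J}\Theta_{z,j}\big\|_{L^2}\le k_n^{-50}$.
\item[\rm(ii)] If $a\ge a_0$ and $\|f_m\|_{L^2}\le Kk_m^{-a}$ for all $m$, then $\|L_v\theta_n-f_n\|_{L^2}\le C(a,K)\,k_n^{-a-1}$.
\item[\rm(iii)] The map $f\mapsto L_v\theta_n-f_n$ is continuous from $\cX$ to $L^2$ with its weak topology.
\end{enumerate}
\end{lem}
\begin{proof}
The construction will not depend on $a$ or $K$. All bounds hold in particular with $a=a_0$ and $K=1$. For a finite sum of waves $Y$, we write $Y\lesssim X$ if, for every $M$, the sum of the norms $\|\cdot\|_M$ of its amplitudes is $\lesssim X$. The number of derivatives lost in the steps below is bounded in terms of $N_n$, which this notation allows.

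\emph{Step 1: splitting the flow.} We have $L_v=L+(P-Q_n)\cdot\nabla$. Write
\[
P-Q_n=P^{\rm mid}+P^{\rm high}+P^{\rm rest}.
\]
Here $P^{\rm mid}$ is the part of $P^{\rm low}-Q_n$ with spatial frequencies at most $k^{3/4}$, and $P^{\rm high}=\sum_{n^{2/3}<m\le n^{3/2}}P_m$. We regard $P^{\rm mid}$ as a sum of waves through its spatial Fourier series. On $[n-2,n+3]$, we regard $P^{\rm high}$ as the sum of the time translates of the waves $W$ and $\overline W$. By \eqref{mid} and \eqref{Pn},
\begin{equation}\label{sizes}
P^{\rm mid}\lesssim k^{3/2-100},\qquad P^{\rm high}\lesssim Kk^{16-2a/3},\qquad
\|P^{\rm rest}\|_\infty\le CKk^{36-3a/2}+\text{negligible}.
\end{equation}
The first term in the last bound comes from the generations $m>n^{3/2}$. The second comes from the frequencies of $P^{\rm low}$ above $k^{3/4}$; it is negligible because $\|\nabla_x^MP^{\rm low}\|_\infty\le C_Mk^{2M/3}$ for every $M$. From \eqref{mid} and \eqref{Pn} we also have $\|P-Q_n\|_\infty\le2k^{-100}$.

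\emph{Step 2: the terms that need no control.} Let $F=(\partial_t-\Delta)^{-1}f_n^\sharp$, defined by Fourier series. Then
\[
\|F\|_{L^2}\le Ck^{-10}\|f_n\|_{L^2},\qquad \|\nabla F\|_{L^2}\le Ck^{-5}\|f_n\|_{L^2}.
\]
Hence $L_v(\vartheta(t-n)F)$ differs from $\vartheta(t-n)f_n^\sharp$ by at most $CKk^{-a-5}$ in $L^2$.

Let $Y_{\rm I}$ be the sum of the waves $e^{i\zeta\cdot x}Rc_{z,\tau,\zeta}$ over the terms of type I. By Lemma \ref{solver}, $LY_{\rm I}$ is the sum of these terms, up to a negligible error. Their labels have length at most $k^5$, so
\[
\|(P-Q_n)\cdot\nabla Y_{\rm I}\|_\infty\lesssim k^{-100}k^5Kk^{22-a}=Kk^{-a-73}.
\]

\emph{Step 3: the action of $P^{\rm mid}$ on a packet.} Fix a packet $\Theta=\Theta_{z,j}$ with carrier $\beta$, and work in the tube $B_1(z,\be_z)$. For a sum of waves $Y$, put
\[
\mathcal KY=-R(P^{\rm mid}\cdot\nabla Y),\qquad \mathcal SY=\sum_{l<N_n}\mathcal K^lY .
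\]
This is defined provided that all labels which arise are elliptic at $z$ or stretched at $(z,\be_z)$. We check this in each use. All these labels will have length $O(k^{3/2})$, so each application of $\mathcal K$ gains a factor $k^{-97}$. We apply $R$ at most $2N_n$ times in succession. Since $N_n^2h^{-1/2}\to0$, all supports stay in $B_{3/4}(z,\be_z)$. Lemma \ref{solver} and a telescoping sum give
\begin{equation}\label{telescope}
(L+P^{\rm mid}\cdot\nabla)\mathcal SY=LY+\text{negligible}\qquad\text{if }Y\lesssim1 .
\end{equation}

Put $\Theta'=\mathcal S\Theta$. The labels involved are within $N_nk^{3/4}\le k/n$ of $\beta$, so they are stretched. Thus $\Theta'-\Theta\lesssim k^{-97}$, and $(L+P^{\rm mid}\cdot\nabla)\Theta'$ is negligible.

\emph{Step 4: the action of $P^{\rm high}$ on a packet.} Let $W_\Theta$ be the sum of the fields $W$ assigned to $\Theta$, without their conjugates or translates. These waves are part of $P^{\rm high}$, and $W_\Theta\lesssim Kk^{22-a}$. Put
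\[
H=(P^{\rm high}-W_\Theta)\cdot\nabla\Theta',\qquad \Theta''=-\mathcal SRH .
\]
In $H$ we omit the waves of $P^{\rm high}$ whose translated cells miss the tube, since they contribute zero.

We check that $\Theta''$ is defined. Every label involved has the form
\[
\nu=\beta\pm(\zeta-\alpha)+\sigma,\qquad |\sigma|\le2N_nk^{3/4},
\]
where $\zeta-\alpha$ is the label of a field $W$ with grid point $\tilde z\in Z_m$ and $n^{2/3}<m\le n^{3/2}$. Note that $|\zeta-\alpha|\le3k_m$.

If $k>n^2k_m$, then $|\nu-\beta|\le k/n$, so $\nu$ is stretched. If $k\le n^2k_m$, then $(z,j)$ is a neighbor of $\tilde z$. The exception in Lemma \ref{carriers} corresponds exactly to $W_\Theta$, which has been removed. So \eqref{nonres} applies. Using $k\le m^4k_m$ and $|\beta|^2=\Lambda(t_z)+O(k)$, we obtain
\[
\big||\nu|^2-\Lambda(t_z)\big|\ge k_m^2m^{-31}-m^8k_m^{7/4}\ge k^{3/2},
\]
because $k_m^{1/4}\ge m^{50}$. In this case $\nu$ is elliptic.

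It follows that $\Theta''\lesssim Kk^{17-2a/3}$. By \eqref{telescope}, $(L+P^{\rm mid}\cdot\nabla)\Theta''$ equals $-H$ up to a negligible error. Therefore
\begin{align*}
L_v(\Theta'+\Theta'')-W_\Theta\cdot\nabla\Theta
={}&W_\Theta\cdot\nabla(\Theta'-\Theta)+P^{\rm high}\cdot\nabla\Theta''\\
&+P^{\rm rest}\cdot\nabla(\Theta'+\Theta'')+\text{negligible}.
\end{align*}
Up to negligible errors, the sup norms of the three terms on the right are
\begin{equation}\label{three}
\lesssim Kk^{-a-74},\qquad \lesssim K^2k^{35-4a/3},\qquad \lesssim Kk^{38-3a/2}.
\end{equation}

\emph{Step 5: summation.} Define
\[
\theta_n=\vartheta(t-n)F+Y_{\rm I}+\sum_\Theta(\Theta'+\Theta''),
\]
where the sum is over the packets of generation $n$. There are at most $k^2$ of them. By Lemma \ref{control}, $\sum_\Theta W_\Theta\cdot\nabla\Theta$ is the sum of the terms of type II, up to a negligible error. Since $a\ge200$, property (ii) follows from \eqref{atoms}, Step 2 and \eqref{three}. Property (i) follows from the bounds on $F$, $Y_{\rm I}$, $\Theta'-\Theta$ and $\Theta''$ with $a=a_0$.

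Each $P_m$, and also $\theta_n-\vartheta(t-n)F$, depends continuously in $C^\infty$ on finitely many Fourier coefficients of $f$. By \eqref{Pn}, $v$ depends continuously on $f$ in the sup norm. Finally, $f_n\mapsto(F,\nabla F)$ is bounded and linear. This proves (iii).
\end{proof}

\subsection{The fixed point}

We now prove the main result, stated for general diffusivity.

\begin{thm}\label{main}
Let $\kappa,T,p>0$. Consider the smooth, real, divergence-free, $T$-periodic fields $v$ on $\T^2$ for which \eqref{AD} has a smooth real solution $u\not\equiv0$ with
\[
\|u(t)\|_{L^2(\T^2)}\le Ce^{-t^p}\qquad(t\ge0).
\]
These fields are dense in $\cV$ in the $C^\infty$ topology.
\end{thm}
\begin{proof}
Rescale so that $\kappa=1$, and take $A\ge\max(200,p)$. By Lemma \ref{generic}, it suffices to find such a field, with decay $e^{-t^{2A}}$, within distance $\varepsilon$ of $v_0$ in $C^{M_*}$.

We first make sure that the solution will not vanish. Let $n_1=n_0+\lceil T\rceil$. If $n_0$ is large and $n\le n_1+3$, then $n^{2/3}<n_0$ and so $Q_n=0$. Hence the packets that meet $\Omega_{n_1}$ do not depend on $f$. Choose one whose cell lies in $\Omega_{n_1}$. Its norm in $L^2(\Omega_{n_1})$ is at least $k_{n_1}^{-1}$. Lemma \ref{packet} remains true if this packet is replaced by its negative. By the triangle inequality, one of the two signs gives
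\begin{equation}\label{nonzero}
\Big\|\sum_{\text{all packets}}\Theta\Big\|_{L^2(\Omega_{n_1})}\ge k_{n_1}^{-1}.
\end{equation}
We use this sign throughout.

For $f\in\cX$, put $\theta=\sum_{n\ge n_0}\theta_n$. The sum is locally finite. Define
\[
\Phi(f)_n=f_n-(L_v\theta)\big|_{\Omega_n}=-\sum_{m\ge n_0,\ |m-n|\le3}(L_v\theta_m-f_m)\big|_{\Omega_n}.
\]
By Lemma \ref{error}(ii), $\|\Phi(f)_n\|_{L^2}\le Ck_n^{-a_0-1}$. So $\Phi$ maps $\cX$ into itself when $n_0$ is large. It is continuous by Lemma \ref{error}(iii). The Schauder--Tychonoff theorem gives a fixed point $f$. For this $f$, we have $L_v\theta=0$ in the sense of distributions on $t>n_0$.

Next, $v$ is smooth. If $\sup_nk_n^a\|f_n\|_{L^2}<\infty$ for some $a\ge a_0$, then $f=\Phi(f)$ and Lemma \ref{error}(ii) give the same for $a+1$. Thus it holds for every $a$. By \eqref{Pn}, the series $\sum P_n$ converges in every $C^M$. Hence $v\in\cV$ and $\|v-v_0\|_{C^{M_*}}\le\varepsilon$. By parabolic regularity, $\theta$ is smooth for $t>n_0$.

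The function $u=\exp(-t^{2A+1}/(2A+1))\,\theta$ solves \eqref{AD} for $t>n_0$. Its $L^2$ norm is nonincreasing, and $\|\theta\|_{L^2(\Omega_n)}\le Ck_n^3$. For $n+1\le t\le n+2$, it follows that
\[
\|u(t)\|_{L^2}\le\|u\|_{L^2(\Omega_n)}\le Ck_n^3\exp\Big(-\frac{n^{2A+1}}{2A+1}\Big)\le C'e^{-t^{2A}}.
\]
By \eqref{nonzero} and Lemma \ref{error}(i), $u$ does not vanish identically on $\Omega_{n_1}$. Move the origin of time to a multiple of $T$ in $(n_0,n_1]$, which leaves $v$ unchanged. The real part or the imaginary part of $u$ is the required solution.
\end{proof}

\section{Incompleteness of the Floquet solutions}\label{sec:floquet}

Let $U_v:u(0)\mapsto u(T)$ be the period map of \eqref{AD} on $L^2(\T^2;\mathbb C)$. It is compact, and it is injective by backward uniqueness \cite{Poon}. A Floquet solution has the form $e^{\lambda t}\sum_{j\le r}t^j\phi_j(t,x)$, with each $\phi_j$ periodic in time. Its initial value is a generalized eigenvector of $U_v$.

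\begin{cor}\label{floquet}
Let $\kappa,T>0$. For a dense set of $v\in\cV$, the closed span of the initial values of the Floquet solutions has infinite codimension in $L^2(\T^2)$.
\end{cor}
\begin{proof}
Let $v$ and $u$ be given by Theorem \ref{main} with $p=2$. Put $U=U_v$ and $u_0=u(0)$, so that $\|U^nu_0\|^{1/n}\to0$. The adjoint $U^*$ is the period map of $\tilde v(t,x)=-v(-t,x)$. A generalized eigenvector $\phi$ of $U^*$ lies in a finite-dimensional invariant subspace $V$, on which $U^*$ is invertible. For every $j\ge0$,
\[
|\langle U^ju_0,\phi\rangle|=\big|\langle U^{n+j}u_0,(U^*|_V)^{-n}\phi\rangle\big|\le C^n\|U^{n+j}u_0\|\,\|\phi\|\longrightarrow0 .
\]
Thus all the vectors $U^ju_0$ are orthogonal to $\phi$. They are linearly independent. Otherwise they would span a nonzero finite-dimensional invariant subspace on which $U$ is nilpotent, contradicting injectivity. The conclusion therefore holds for $\tilde v$, and $v\mapsto\tilde v$ is a homeomorphism of $\cV$.
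\end{proof}

\begin{rmk}
Flows and solutions that depend on only two coordinates give superexponential decay and incompleteness on $\T^d$ for every $d\ge2$. The dimension is optimal, since an incompressible flow on $\T^1$ is a uniform translation.
\end{rmk}

\section{Conclusion}\label{sec:concl}

Smoothness, incompressibility and periodicity in time do not force a passive scalar to decay at most exponentially, even in two dimensions. The exceptional flows are dense. In particular, they can be arbitrarily weak, or arbitrarily close to any steady flow.

Three questions are not answered here. Our flows are smooth, and the construction uses cutoffs, so the case of real-analytic flows remains. The rate $e^{-t^p}$ is slower than the double exponential rate allowed by logarithmic convexity. Finally, the flow depends on $\kappa$ and the initial datum is specially prepared, so the theorem says nothing about typical flows or typical data.

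\appendix
\section{A right inverse for the model operator}

We use the notation of the stretched case in the proof of Lemma \ref{solver}. The operator $\cM$ in \eqref{model} is, up to a multiple, an annihilation operator. Its right inverse is the classical Cauchy kernel with a Gaussian weight.

\begin{lem}\label{modelinv}
There is a linear operator $S$, depending continuously on $(b_z,s)$, that maps amplitudes supported in $B_r(z,\be)$, $r\le7/8$, to amplitudes supported in $B_{r+8h^{-1/2}}(z,\be)$, and satisfies
\[
|Sc|_M\le C_Mk^{-1}h^4|c|_M,\qquad |\cM Sc-c|_M\le C_Me^{-h/C}|c|_M .
\]
The same bounds hold for $\|\cdot\|_M$. They are uniform in $q\in\R$.
\end{lem}
\begin{proof}
Put $\gamma=-2\xi\eta s$. It is positive and comparable to $k^2h^{-8}$. For $y=(y_1,y_2)\in\R^2$ with $|y|\le\delta=h^{9/2}/k$, define
\[
(V_yc)(t,x)=\exp\Big(iy_1\xi(b_z+s\rho)+iy_2q-\tfrac i2\gamma y_1y_2\Big)\,c(t+y_1,\,x+2y_2\nu).
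\]
The shift changes $t$ by at most $\delta$, and $\rho$ by at most $2\delta|\eta|\le8h^{-7/2}$. This gives the support property. The phase is real, independent of $t$, and linear in $\rho$ with slope $O(h^{9/2})$. So $V_y$ is uniformly bounded in each of the norms. Differentiation gives
\[
\partial_{y_1}V_yc=\big(\partial_t+i\xi(b_z+s\rho)-\tfrac i2\gamma y_2\big)V_yc,\qquad
\partial_{y_2}V_yc=\big(iq+2\nu\cdot\nabla+\tfrac i2\gamma y_1\big)V_yc .
\]
With $\partial=\partial_{y_1}-i\partial_{y_2}$, these combine to
\[
\cM V_yc=\big(\partial-\tfrac\gamma2(y_1-iy_2)\big)V_yc .
\]
Put
\[
\Psi(y)=-\frac{e^{-\gamma|y|^2/4}}{2\pi(y_1-iy_2)},\qquad Sc=\int_{\R^2}\varphi(|y|/\delta)\,\Psi(y)\,V_yc\,dy .
\]
Since $\int|\Psi|\le C\gamma^{-1/2}$, the first bound follows. The distribution $\partial\,(y_1-iy_2)^{-1}$ is $2\pi$ times the Dirac mass at the origin. Hence $-\big(\partial+\frac\gamma2(y_1-iy_2)\big)\Psi$ is the Dirac mass, and integration by parts gives
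\[
\cM Sc=c-\int_{\R^2}\partial\big[\varphi(|y|/\delta)\big]\,\Psi(y)\,V_yc\,dy .
\]
The last integrand is supported in $\delta/2\le|y|\le\delta$, and $\gamma\delta^2$ is comparable to $h$. This proves the second bound.
\end{proof}

\end{document}
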